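\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\hat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\area}{area}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{kut}[lemma]{Koebe Uniformization Theorem}
\newtheorem{mainunif}[lemma]{Main Uniformization Theorem}
\newtheorem{mainrigid}[lemma]{Main Rigidity Theorem}
\newtheorem{mainindex}[lemma]{Null Graph Theorem}
\newtheorem{cil}[lemma]{Circle Index Lemma}
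\newtheorem{ial}[lemma]{Index Additivity Lemma}
\newtheorem{normalization}[lemma]{Normalization}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Uniformization of CLE carpets, via fixed-point index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the carpet of a conformal loop ensemble $\mathrm{CLE}_\kappa$, for $8/3<\kappa\le 4$, almost surely has a canonical uniformization by a round Sierpi\'nski carpet. Remove finitely many of its holes from the sphere, and map what remains conformally onto a circle domain. As more holes are removed, in any order, the normalized maps converge uniformly to a homeomorphism of the carpet onto a round carpet of zero area. Its inverse is the only packing-conformal parametrization of the carpet, up to M\"obius and anti-M\"obius transformations. This settles the uniformization problem studied by Rohde and Werness, and answers two questions of Ntalampekos for CLE carpets.

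The proof adapts the fixed-point argument for the rigidity of disk configurations. The maps to be compared are not known in advance to be conformal or quasisymmetric. We show instead that their graphs over the carpet have zero area, so that a generic translation leaves all fixed points in finitely many disks.

The result is deduced from a deterministic theorem. We close with an example showing that its hypothesis cannot be dropped at even one point, and with some open problems.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{carpet} is a set $Y=\Ch\setminus\bigcup_{i\ge0}\inte K_i$ with empty interior, where the $K_i$ are pairwise disjoint closed Jordan domains whose spherical diameters tend to zero. We call the $K_i$ the \emph{holes} of $Y$. The points of $Y^\circ=\Ch\setminus\bigcup_i K_i$ are called \emph{buried}. A carpet is \emph{round} if its holes are round disks. We write $\sigma$ and $\diam_\sigma$ for spherical distance and diameter, and $\diam$ for Euclidean diameter.

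Any two carpets are homeomorphic \cite{Why58}. To ask for a round model of $Y$ which respects its conformal geometry, one starts from the following classical result; see \cite[Chapter 15]{Con95}.

\begin{kut}
Let $I$ be a finite non-empty set of indices. Then $\Omega_I=\Ch\setminus\bigcup_{i\in I}K_i$ admits a conformal map $f_I$ onto the complement of finitely many disjoint closed round disks. This map extends to a homeomorphism of the closures, and is unique up to M\"obius transformations.
\end{kut}

Fix distinct points $z_1,z_2,z_3\in Y$, and call a map \emph{normalized} if it sends them to $0,1,\infty$. The normalized maps $f_I$ are the \emph{Koebe maps} of $Y$. A sequence of finite sets $I_n$ is \emph{exhausting} if each index lies in $I_n$ for all large $n$. One would like to uniformize $Y$ by the limit of the $f_{I_n}$.

The main example for us is random. For $8/3<\kappa\le4$, the conformal loop ensemble $\mathrm{CLE}_\kappa$ is a conformally invariant random collection of disjoint, non-nested Jordan curves in the unit disk $\D$; see \cite{SW12}. The closed domains they bound, together with $K_0=\Ch\setminus\D$, are the holes of the \emph{$\mathrm{CLE}_\kappa$ carpet}, which has zero area. Rohde and Werness raised the problem of uniformizing it. In unpublished work, described in \cite{Nta23}, they showed that the diameters of its holes are square-summable, and that the disks produced by the Koebe maps converge along a subsequence. Ntalampekos then found a limiting map, which goes in the opposite direction.

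\begin{definition}\label{def pc}
Let $Y$ be a carpet of zero area. A \emph{packing-conformal map} onto $Y$ is a continuous surjection $H:\Ch\to\Ch$ with connected fibers, for which there are pairwise disjoint closed round disks $D_i$ so that $H^{-1}(\inte K_i)=\inte D_i$ for all $i$, and so that
\begin{equation}\label{eq pc}
\sigma(H(a),H(b))\le\sum_{D_i\cap\gamma\ne\emptyset}\diam_\sigma K_i
\end{equation}
for all curves $\gamma$ outside a family of conformal modulus zero. Here $a,b$ are the endpoints of $\gamma$.
\end{definition}

\begin{theorem}[{\cite[Theorem 1.1]{Nta23}}]\label{thm nta}
If a carpet $Y$ has zero area and $\sum_i(\diam_\sigma K_i)^2<\infty$, then there is a packing-conformal map onto $Y$.
\end{theorem}

(The statement in \cite{Nta23} allows positive area. It has a further term $\int_\gamma\rho_H\,ds$ in \eqref{eq pc}, with $\int\rho_H^2\le\area Y$, which in our case vanishes for almost every $\gamma$.)

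Theorem \ref{thm nta} allows $H$ to collapse continua, so that $H^{-1}(Y)$ need not be a carpet. It also allows the disks to depend on the subsequence used to construct them. Ntalampekos asks when $H$ and the disks are unique, and when $H^{-1}(Y)$ is a carpet, singling out the case of CLE \cite[Questions 1.5 and 1.6]{Nta23}. Doherty and Miller \cite{DM25} also record the uniqueness problem. Our main result answers both questions for CLE.

\begin{mainunif}\label{main unif}
Let $Y$ be the $\mathrm{CLE}_\kappa$ carpet, where $8/3<\kappa\le4$. Almost surely, for every choice of $z_1,z_2,z_3$, there is a normalized homeomorphism $F$ of $Y$ onto a round carpet of zero area so that the following hold.
\begin{enumerate}
\item For every exhausting sequence $I_n$, the Koebe maps $f_{I_n}$ converge to $F$ uniformly on $Y$.
\item Every packing-conformal map $H$ onto $Y$ restricts to a homeomorphism $H^{-1}(Y)\to Y$. Its inverse is $F$ followed by a M\"obius or an anti-M\"obius transformation.
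\end{enumerate}
\end{mainunif}

Thus $\mathrm{CLE}_\kappa$ determines a random round carpet, up to M\"obius transformations. This carpet does not depend on the domain in which the CLE is drawn: if $\psi$ maps $\D$ conformally onto a Jordan domain, then the Koebe maps of $\psi(Y)$ are $f_I\circ\psi^{-1}$ whenever $0\in I$.

Probability is used only to verify the following condition. Let $Q(x,r)$ be the closed axis-parallel square with center $x$ and side $2r$, and put $A(x,r)=Q(x,2r)\setminus\inte Q(x,r)$.

\begin{definition}\label{def uncrowded}
Let $Y$ be a carpet with $\infty\in\inte K_0$, and set
\[
W(x,r)=\sum_{K_i\cap A(x,r)\ne\emptyset}\min\Big(1,\frac{\diam K_i}{r}\Big)^2 .
\]
We call $Y$ \emph{uncrowded} if it has zero area, if $\sum_{i\ge1}(\diam K_i)^2<\infty$, and if
\begin{equation}\label{eq star}
\liminf_{r\to0}W(x,r)<\infty\qquad\text{for every }x\in Y.
\end{equation}
\end{definition}

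\begin{mainrigid}\label{main rigid}
The conclusions of Theorem \ref{main unif} hold for every uncrowded carpet.
\end{mainrigid}

No bound is imposed on the shape of any hole or on the relative distance between two holes. The bound in \eqref{eq star}, and the scales at which it holds, may depend on $x$.

\medskip
Section \ref{sec related} reviews related work, and Section \ref{sec index} collects what we need about fixed-point index. In Section \ref{sec null} we prove our main technical result, the Null Graph Theorem \ref{null graph}. In Section \ref{sec main} we deduce the main theorems from it, assuming four propositions, which are proved in Sections \ref{sec tame}--\ref{sec cle}. Section \ref{sec open} contains further remarks and open problems.

\section{Related work}\label{sec related}

\subsection{Circle domains}
He and Schramm uniformized countably connected domains by circle domains \cite{HS93}, and proved rigidity for circle domains whose boundary has $\sigma$-finite length \cite{HS94}. Schramm \cite{Sch95} uniformized domains with uniformly fat complementary components; a recent result under other geometric conditions is \cite{LR26}. Proofs of the full Koebe conjecture, and of the rigidity of circle domains with conformally removable boundary, have been announced in \cite{OAI26a,OAI26b}. These theorems concern conformal maps of connected open sets. A carpet has no interior, so they do not apply to it.

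\subsection{Carpets with uniform geometry}
Bonk \cite{Bon11} showed that a carpet whose holes are uniformly relatively separated uniform quasidisks can be made round by a quasiconformal map. Quasisymmetric maps between round carpets of zero area are M\"obius or anti-M\"obius \cite{BKM09}, which gives uniqueness. Uniformization by square carpets, under weaker but still uniform hypotheses, is carried out in \cite{Nta20}. The map in Theorem \ref{thm nta} may be taken to be a homeomorphism if the holes are uniformly fat \cite{Nta23}.

\subsection{CLE carpets}
CLE carpets do not have uniform geometry. Indeed, Cai, Li, and Mesikepp \cite{CLM24} proved that they are almost surely not quasisymmetric to any round carpet. A proof of the square-summability of the diameters is given by Doherty and Miller \cite{DM25}. We need a local form of that result, and prove it in Lemma \ref{lem local}.

\subsection{Sources of the method}
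Fixed-point index was brought to these problems by Strebel and by He and Schramm \cite{HS93}, who also use small perturbations to remove unwanted fixed points. Merenkov \cite{Mer12} applied it to quasisymmetric maps of relative Schottky sets. We follow the form of the argument given by Mishchenko \cite{Mis13} for thin disk configurations: if two configurations are not equivalent, one normalizes them so that three pairs of disks are nested, and then additivity of the index gives a contradiction. In \cite{Mis13} the complement of the disks consists of curvilinear triangles, on which a map of non-negative index can be chosen. Here it is a fractal, and the new point is to show that it contributes nothing.

Our averaging arguments are versions of Schramm's transboundary extremal length \cite{Sch95}. That control along one sequence of scales at each point can suffice is an idea of Heinonen and Koskela \cite{HK95}. Finding good annuli around every point of a random fractal is also the strategy of \cite{KMS22}, for the removability of $\mathrm{SLE}_4$.

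\section{Fixed-point index preliminaries}\label{sec index}

\begin{definition}
Let $C\subset\C$ be a circle, oriented counterclockwise, and let $\phi:C\to\C$ be continuous with no fixed point. The \emph{fixed-point index} $\eta(\phi)$ is the winding number of $\phi(z)-z$ about $0$ as $z$ traverses $C$.
\end{definition}

\begin{cil}[{\cite[Lemma 2.2]{HS93}; see also \cite[Section 3]{Mis13}}]\label{cil}
Let $D,\tilde D\subset\C$ be closed round disks, and let $\phi:\partial D\to\partial\tilde D$ be an orientation-preserving homeomorphism with no fixed point. Then $\eta(\phi)\ge0$. If one disk contains the other, then $\eta(\phi)=1$.
\end{cil}

\begin{ial}\label{ial}
Let $R\subset\C$ be a compact region bounded by an outer circle $C_0$ and inner circles $C_1,\dots,C_k$, all disjoint. If $h:R\to\C$ is continuous with no fixed point, then $\eta(h|_{C_0})=\sum_{i=1}^k\eta(h|_{C_i})$.
\end{ial}

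This holds because $C_0$ is homologous to $C_1+\dots+C_k$ in $R$.

Call two sets \emph{nested} if one lies in the interior of the other. The next two statements are adapted from \cite[Sections 4 and 7]{Mis13}.

\begin{lemma}\label{lem three}
Let $h$ be an orientation-preserving homeomorphism of $\Ch$. Let $\{D_i\}_{i\in J}$ be finitely many disjoint closed round disks whose interiors contain all fixed points of $h$, and suppose each $h(D_i)$ is round. Then $D_i$ and $h(D_i)$ are nested for at most two $i\in J$.
\end{lemma}

\begin{proof}
Suppose they are nested for $i=a,b,c$. Conjugate so that $\infty$ is interior to both $D_a$ and $h(D_a)$. Then $R=\Ch\setminus\bigcup_J\inte D_i$ and the disks $D_i$, $i\ne a$, lie in $\C$, as do their images. Write $\eta_i=\eta(h|_{\partial D_i})$. Lemma \ref{cil} gives $\eta_b=\eta_c=1$, and $\eta_i\ge0$ for $i\neq a$. Applied to the disks complementary to $D_a$ and $h(D_a)$, it gives $\eta_a=1$. Lemma \ref{ial} now yields $1=\sum_{i\ne a}\eta_i\ge2$.
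\end{proof}

\begin{normalization}\label{normalization}
Let $D_a,D_b,D_c$ be disjoint closed round disks. Let $\tilde D_a,\tilde D_b,\tilde D_c$ be disjoint sets, each a closed round disk or a point. Then there is a M\"obius transformation $m$ so that either $m(\tilde D_v)=D_v$ for all $v=a,b,c$, or $m(\tilde D_v)$ and $D_v$ are nested for all $v=a,b,c$.
\end{normalization}

\begin{proof}
Move each triple so that its first member has the form $\{|z|\ge R\}$ and its second the form $\{|z|\le r\}$, allowing $R=\infty$ and $r=0$. The third members then have non-zero Euclidean centers. Multiply one triple by a complex constant to make these centers agree. Now each pair $D_v,\tilde D_v$ is equal or nested.

If exactly one or two pairs are equal, choose two indices $u,v$ which include those of the equal pairs. Take a coordinate in which $\partial D_u$ and $\partial D_v$ are both centered at $0$, and dilate the second triple by $1+\eps$. The equal pairs become nested, and for small $\eps>0$ the nested pairs remain so.
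\end{proof}

\section{The main technical result, the Null Graph Theorem}\label{sec null}

Give $\Ch\times\Ch$ the maximum of the two spherical distances. A subset is \emph{null} if its two-dimensional Hausdorff measure is zero.

\begin{mainindex}\label{null graph}
Let $S$ be a round carpet with holes $D_i$. Let $g$ be a uniform limit of orientation-preserving homeomorphisms $g_n$ of $\Ch$, so that for each $i$ the set $g_n(D_i)$ is a round disk for all large $n$. Suppose that $g$ is not constant on $S$, and that $\{(z,g(z)):z\in S^\circ\}$ is null. Then $g$ agrees on $S$ with a M\"obius transformation.
\end{mainindex}

\begin{proof}
The statement is unaffected by composition with M\"obius transformations on either side. Put $\tilde D_i=g(D_i)$. This is a Hausdorff limit of round disks. It is not all of $\Ch$, since otherwise the diameter of $g_n(S)$ would tend to zero. So it is a round disk or a point, and its interior misses $g(S)$.

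For large $n$ the graph of $g_n$ over $\partial D_i$ is a curve of length at most $4\pi$, since each coordinate runs once around a circle. Hence the graph of $g$ over $\partial D_i$ has finite length. It follows that the graph of $g$ over all of $S$ is null.

\begin{claim}\label{claim triples}
If $\tilde D_a,\tilde D_b,\tilde D_c$ are disjoint, then a M\"obius transformation carries them to $D_a,D_b,D_c$.
\end{claim}

Suppose not. By Normalization \ref{normalization} we may assume that $D_v$ and $\tilde D_v$ are nested for $v=a,b,c$, and that $\infty\notin S$. The set
\[
\{z-g(z):z\in S,\ g(z)\ne\infty\}
\]
is a locally Lipschitz image of a null set, so it has zero area. Choose $w\in\C$ outside it, small enough that $D_v$ and $\tilde D_v+w$ are still nested for $v=a,b,c$.

Then $g+w$ has no fixed point on $S$. It therefore has none in some neighborhood of $S$, and this neighborhood contains all but finitely many holes. So there is a finite set $J\supset\{a,b,c\}$ for which $g+w$ has no fixed point on the compact set $\Ch\setminus\bigcup_J\inte D_i$. For large $n$ the same is true of $h=g_n+w$. Also for large $n$, the sets $h(D_i)$, $i\in J$, are round, and $D_v$ and $h(D_v)$ are nested for $v=a,b,c$. This contradicts Lemma \ref{lem three}, and proves the claim.

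\medskip
Next let $x_1,\dots,x_4\in S$ have distinct images, and use coordinates in which these points and their images are finite. Every point of a carpet is a limit of holes, so we may take four sequences of holes shrinking to $x_1,\dots,x_4$. Their images shrink to the $g(x_k)$ and are eventually disjoint. By Claim \ref{claim triples}, the images are then true disks with the same pairwise inversive distances as the holes. For disks with centers $c_k$ and radii $r_k$ these distances are
\[
\delta_{kl}=\frac{|c_k-c_l|^2-r_k^2-r_l^2}{2r_kr_l},
\qquad\text{so that}\qquad
\frac{\delta_{13}\delta_{24}}{\delta_{14}\delta_{23}}\longrightarrow
\left|\frac{(x_1-x_3)(x_2-x_4)}{(x_1-x_4)(x_2-x_3)}\right|^2 .
\]
Thus $g$ preserves the absolute cross-ratio of any four points of $S$ with distinct images.

A carpet is connected, and remains so after the removal of finitely many points, since it is homeomorphic to the standard one. In particular $g(S)$ is infinite. Given $x\in S$, choose two more points of $S$ so that the three images are distinct. Arrange that these three points are $0,1,\infty$, and that $g$ fixes them. On the non-empty relatively open set $S'=\{z\in S:g(z)\ne0,1,\infty\}$ we have
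\[
|g(z)|=|z|,\qquad |g(z)-1|=|z-1|.
\]
Hence $S'$ is also closed in the connected set $S\setminus\{0,1,\infty\}$, and so equals it. In particular $g(z)\neq g(x)$ for all other $z\in S$. As $x$ was arbitrary, $g$ is injective on $S$.

So $g$ preserves all absolute cross-ratios on $S$. In the coordinates just chosen it is then a Euclidean isometry fixing $0$ and $1$, hence the identity or $z\mapsto\bar z$. In the second case $\tilde D_i$ would be the mirror image of $D_i$, because its interior misses $g(S)$. Then $g:\partial D_i\to\partial\tilde D_i$ would reverse orientation, which is impossible for a uniform limit of the $g_n$.
\end{proof}

\section{Proofs of the main theorems}\label{sec main}

In this section and the next two, $Y$ is an uncrowded carpet, except where CLE is mentioned.

\begin{definition}
A map $G:\Ch\to\Ch$ is \emph{tame} if it is a uniform limit of homeomorphisms, if $\sum_i(\diam_\sigma G(K_i))^2<\infty$, and if there is a constant $C$ with the following property. For almost every horizontal and almost every vertical line, every closed segment $\tau$ of that line satisfies
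\begin{equation}\label{eq tame}
\diam_\sigma G(\tau)\le C\sum_{K_i\cap\tau\ne\emptyset}\diam_\sigma G(K_i).
\end{equation}
\end{definition}

M\"obius and anti-M\"obius transformations are bi-Lipschitz, so postcomposing with them preserves tameness. We will use the following four propositions.

\begin{proposition}\label{prop graph}
If $F$ and $G$ are tame and $F$ is injective, then $\{(F(x),G(x)):x\in Y^\circ\}$ is null.
\end{proposition}

\begin{proposition}\label{prop pc}
Let $H$ be a packing-conformal map onto $Y$. Then $H^{-1}(Y)$ is a round carpet, which $H$ maps homeomorphically onto $Y$. The inverse extends to a tame homeomorphism of $\Ch$ sending each $K_i$ onto $D_i$.
\end{proposition}

\begin{proposition}\label{prop koebe}
The Koebe maps extend to orientation-preserving homeomorphisms of $\Ch$ in such a way that, for every exhausting sequence $I_n$, a subsequence of the $f_{I_n}$ converges uniformly to a tame map.
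\end{proposition}

\begin{proposition}\label{prop cle}
For $8/3<\kappa\le4$, the $\mathrm{CLE}_\kappa$ carpet is almost surely uncrowded.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main rigid}]
Let $H$ be any packing-conformal map onto $Y$; one exists by Theorem \ref{thm nta}. Follow the homeomorphism of Proposition \ref{prop pc} by a M\"obius or anti-M\"obius transformation, to obtain a normalized, orientation-preserving, tame homeomorphism $F$. Then $S=F(Y)$ is a round carpet and $S^\circ=F(Y^\circ)$. Proposition \ref{prop graph} with $G=F$ shows that $S$ has zero area.

Let $I_n$ be exhausting. By Proposition \ref{prop koebe}, every subsequence of the $f_{I_n}$ has a further subsequence converging uniformly to a tame map $G$. Along it, put $g_n=f_{I_n}\circ F^{-1}$ and $g=G\circ F^{-1}$. The graph of $g$ over $S^\circ$ is null by Proposition \ref{prop graph}, and $g$ fixes the points $0,1,\infty$ of $S$. By the Null Graph Theorem \ref{null graph}, $g$ is the identity on $S$. Thus $G=F$ on $Y$, which proves (1).

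It follows from (1) that $F|_Y$ does not depend on $H$. This proves (2).
\end{proof}

Theorem \ref{main unif} follows from Theorem \ref{main rigid} and Proposition \ref{prop cle}.

\section{Pairs of tame maps}\label{sec tame}

In this section we prove Proposition \ref{prop graph}. Put $\Phi=(F,G)$. This map is injective, and diameters of its images are measured in $\Ch\times\Ch$. The numbers $e_i=\diam\Phi(K_i)$ are square-summable, and $\Phi$ satisfies \eqref{eq tame} with some constant $C$.

\begin{observation}\label{obs max}
Every sufficiently small square $Q$ satisfies $\diam\Phi(Q)\le2\diam\Phi(\partial Q)$.
\end{observation}

Indeed, let $f$ be a homeomorphism of $\Ch$ with $\diam_\sigma f(Q)<1$. Let $B\supset f(\partial Q)$ be a closed disk of spherical radius $\diam_\sigma f(\partial Q)$. The complement of $B$ is connected, misses $f(\partial Q)$, and is too large to lie in $f(Q)$. So $f(Q)\subset B$. Now apply this to homeomorphisms approximating $F$ and $G$.

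For $x\in Y^\circ$, let $\nu(x,s)$ be the sum of $e_i^2$ over those $i$ for which $\Phi(K_i)$ lies in the closed ball of radius $s$ about $\Phi(x)$.

\begin{lemma}\label{lem density}
For every $x\in Y^\circ$ we have $\limsup_{s\to0}\nu(x,s)/s^2>0$.
\end{lemma}

\begin{proof}
Suppose instead that $\nu(x,s)=o(s^2)$. Let $\rho(z)=\dist(\Phi(z),\Phi(x))$, and let $J(s)$ be the set of $i$ with $\min_{K_i}\rho\le s$. Since $x$ is buried and $\Phi$ is injective, each index leaves $J(s)$ as $s\to0$. Hence $\sup_{i\in J(s)}e_i\to0$. For small $s$ and $i\in J(s)$ we therefore have $e_i^2\le\nu(x,s+e_i)\le(s+e_i)^2/4$, which gives $e_i\le s$. Consequently
\begin{equation}\label{eq small}
\sum_{i\in J(s)}e_i^2\le\nu(x,2s)=o(s^2).
\end{equation}

By \eqref{eq star} there are a constant $M$ and arbitrarily small $r$ with $W(x,r)\le M$. For such an $r$ put $s=\max_{Q(x,r)}\rho$. Then $s>0$, and $s\to0$ as $r\to0$.

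Choose $t\in[r,2r]$ and $y\in[0,r]$ uniformly at random. Let $\gamma$ be the path which starts at the point $x+(r,y)$ of $Q(x,r)$, moves right until it reaches $\partial Q(x,t)$, and then goes once around $\partial Q(x,t)$. It lies in $A(x,r)$, and meets $K_i$ with probability at most $2\min(1,\diam K_i/r)$. Let $\lambda$ be the sum of $e_i$ over those $i\in J(2s)$ for which $K_i$ meets $\gamma$. By the Cauchy--Schwarz inequality and \eqref{eq small},
\[
\E\lambda\le2\sqrt M\Big(\sum_{i\in J(2s)}e_i^2\Big)^{1/2}=o(s).
\]
The path consists of six segments, which almost surely lie on lines where \eqref{eq tame} holds. So if $r$ is small we may fix such a path with $6C\lambda<s/2$.

Stop $\gamma$ when $\rho$ first reaches $2s$, if it ever does. Every hole meeting the stopped path has its index in $J(2s)$. So the image of the stopped path under $\Phi$ has diameter at most $6C\lambda<s/2$. Since $\rho\le s$ at the starting point, $\rho$ never reaches $2s$, and the bound applies to all of $\gamma$. Observation \ref{obs max} now gives
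\[
s\le\diam\Phi(Q(x,t))\le2\diam\Phi(\partial Q(x,t))<s,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop graph}]
Let $Y_k$ be the set of $x\in Y^\circ$ at which the upper limit in Lemma \ref{lem density} exceeds $1/k$. Fix $N$. For each $x\in Y_k$, choose a closed ball about $\Phi(x)$ which misses $\Phi(K_0),\dots,\Phi(K_N)$, and whose radius $s<1/N$ satisfies $s^2<k\nu(x,s)$. By the $5r$-covering lemma there is a disjoint subfamily, with radii $s_j$, whose five-fold enlargements cover $\Phi(Y_k)$. Disjointness gives
\[
\sum_js_j^2\le k\sum_{i>N}e_i^2 .
\]
Letting $N\to\infty$ shows that $\Phi(Y_k)$ is null. Finally, $Y^\circ=\bigcup_kY_k$.
\end{proof}

\section{Proof of Propositions \ref{prop pc} and \ref{prop koebe}}\label{sec maps}

Both proofs rest on the following consequence of \eqref{eq star}.

\begin{lemma}\label{lem average}
Let $x\in Y$ and $\eps,\delta>0$. There are $t_0>0$ and a random variable $t\in[t_0,\delta]$, with bounded density, so that the probabilities $p_i=\Prob(\partial Q(x,t)\cap K_i\ne\emptyset)$ satisfy
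\[
\sum_{i:\,x\notin K_i}p_i^2\le\eps^2 .
\]
\end{lemma}

\begin{proof}
Take $M>\liminf_{r\to0}W(x,r)$ and an integer $N\ge M/\eps^2$. For any $r>0$, the holes which neither contain $x$ nor lie in $\inte Q(x,r)$ stay a definite distance from $x$, because only finitely many have diameter at least $r/2$. So we may choose $\delta/2>r_1>\dots>r_N$ with $W(x,r_k)\le M$, in such a way that a hole not containing $x$ meets at most one $A(x,r_k)$. Pick $k\le N$ uniformly, and then $t\in[r_k,2r_k]$ uniformly. A hole which meets $A(x,r_k)$ and does not contain $x$ has $p_i\le N^{-1}\min(1,\diam K_i/r_k)$. The sum is therefore at most $M/N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop pc}]
Precomposition with a M\"obius transformation preserves Definition \ref{def pc}, so assume $\infty\in\inte D_0$. Then $d_i=\diam D_i$, for $i\ge1$, is square-summable. Put $S=H^{-1}(Y)$ and $X=\Ch\setminus\bigcup_iD_i$. Note that $H(D_i)=K_i$ and $H(\partial D_i)=\partial K_i$.

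\begin{claim}\label{claim lines}
In any given direction, almost every line $L$ is such that $H(L\cap X)$ has zero length.
\end{claim}

A family of modulus zero admits a non-negative $L^2$ function with infinite integral over each of its rectifiable curves. So for almost every $L$, inequality \eqref{eq pc} holds on all segments of $L$. Also $\sum_{D_i\cap L\ne\emptyset}\diam_\sigma K_i$ is finite for almost every $L$, because $\sum_{i\ge1}d_i\diam_\sigma K_i<\infty$. Removing $D_0,\dots,D_N$ from such a line leaves finitely many open intervals, and each remaining disk meets at most one of them. The images of these intervals cover $H(L\cap X)$. By \eqref{eq pc} their diameters add up to at most the part of this series with $i>N$. The claim follows on letting $N\to\infty$.

\medskip
We next show that $H$ is injective on $S$. Suppose that $x\in Y$ and that the continuum $E=H^{-1}(x)$ is not a point. Let $D=D_j$ if $x\in K_j$, and let $D=\emptyset$ if $x$ is buried. We construct a compact set $B'$ disjoint from $E$, and a family of parallel segments $[a,b]$ with
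\[
a\in E,\qquad b\in B',\qquad (a,b]\cap D=\emptyset,
\]
whose lines fill a strip of some width $c>0$.

If $E\subset\partial D$, take short segments leaving $D$ from a small arc of $E$. Otherwise, since $\Ch\setminus D$ is connected, there is an open disk $B\subset\C\setminus D$ meeting both $E$ and its complement. It contains a non-degenerate continuum $E'\subset E$, and a closed disk $B'$ disjoint from $E$. Choose a line which meets $E'$ and $\inte B'$ but does not contain $E'$. All nearby parallel lines on one side of it meet both $E'$ and $B'$, and these supply the segments.

Choose $\delta$ so that $Q(x,\delta)$ misses $H(B')$, and also misses $K_0$ unless $x\in K_0$. Apply Lemma \ref{lem average}, and put $u(z)=\Prob(z\in Q(x,t))$. The function $u$ is Lipschitz, equals $1$ at $x$, and vanishes on $H(B')$. It maps $K_i$ onto an interval of length $p_i$. On each $(a,b]$ the function $u\circ H$ takes every value in $[0,1)$. By Claim \ref{claim lines}, almost every line $L$ of the strip therefore satisfies
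\[
1\le\sum_{i\ge1:\ x\notin K_i,\ D_i\cap L\ne\emptyset}p_i .
\]
Integrating over $L$ gives $c\le\eps(\sum_{i\ge1}d_i^2)^{1/2}$. This is false for small $\eps$.

So $H:S\to Y$ is a homeomorphism. By invariance of domain $S$ has empty interior, so it is a round carpet. Extend $H^{-1}|_Y$ by homeomorphisms $K_i\to D_i$, using the Schoenflies theorem. The diameters on both sides tend to zero, so we obtain a homeomorphism $F$ of $\Ch$, with $F(Y^\circ)=X$.

It remains to check \eqref{eq tame}. For $\pi,\pi'\in\{\operatorname{Re},\operatorname{Im}\}$, the plane set $\{(\pi(w),\pi'(H(w))):w\in X\}$ is analytic, hence measurable. By Claim \ref{claim lines}, almost all of its vertical sections have measure zero. By Fubini's theorem, so do almost all of its horizontal sections. That is, for almost every horizontal or vertical line $\ell$, both coordinate projections of $F(\ell\cap Y^\circ)$ have measure zero.

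Let $\tau$ be a segment of such a line, disjoint from $K_0$. Each projection of $F(\tau)$ is an interval, covered up to measure zero by the projections of those $D_i$ for which $K_i$ meets $\tau$. Hence $\diam F(\tau)\le\sqrt2\sum_{K_i\cap\tau\ne\emptyset}d_i$. This gives \eqref{eq tame}, since the two metrics are comparable outside $D_0$. If $\tau$ meets $K_0$, then \eqref{eq tame} holds as soon as $C\diam_\sigma D_0\ge\diam_\sigma\Ch$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop koebe}]
Identify each $K_i$ with the closed unit disk by a fixed homeomorphism. For $i\in I$, extend $f_I$ over $K_i$ by sending radii linearly to spherical radii of the corresponding round disk. Each of these disks is at most a hemisphere, since its interior contains neither $0$ nor $\infty$.

Write $f_n=f_{I_n}$, and assume $0\in I_n$. Put $d_i^n=\diam_\sigma f_n(K_i)$ for $i\in I_n$, and $d_i^n=0$ otherwise. Put $\rho_n=2|f_n'|/(1+|f_n|^2)$ on $\Omega_{I_n}$, and $\rho_n=0$ elsewhere. The sphere has finite area, and $\area\Omega_{I_n}\to\area Y=0$. So for an absolute constant $C_0$,
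\begin{equation}\label{eq energy}
\sum_i(d_i^n)^2\le C_0^2,\qquad \int_\C\rho_n\le(4\pi\area\Omega_{I_n})^{1/2}\to0 .
\end{equation}
The diameter of a connected set is at most its one-dimensional Hausdorff content. Hence every rectifiable curve $\alpha$, with or without its endpoints, satisfies
\begin{equation}\label{eq length}
\diam_\sigma f_n(\alpha)\le\int_\alpha\rho_n\,ds+\sum_{K_i\cap\alpha\ne\emptyset}d_i^n .
\end{equation}

We first show that the maps $f_n|_Y$ are equicontinuous at each $x\in Y$. Let $U=\Ch\setminus K_j$ if $x\in K_j$, and let $U=\Ch$ if $x$ is buried. Take an open arc $V'\subset U$ joining two of $z_1,z_2,z_3$, with $x\notin\overline{V'}$. Choose $\delta$ so that $Q(x,\delta)$ misses $V'$, and apply Lemma \ref{lem average} with a small $\eps$. By the Schoenflies theorem there is a connected set $V\subset U\cap\inte Q(x,t_0)$ whose closure contains a neighborhood of $x$ in $Y$.

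By \eqref{eq energy}, for large $n$ the expectation of
\[
\int_{\partial Q(x,t)}\rho_n\,ds+\sum_{i:\ x\notin K_i,\ K_i\cap\partial Q(x,t)\ne\emptyset}d_i^n
\]
is at most $2C_0\eps$. Fix $t$, depending on $n$, for which this quantity is at most $2C_0\eps$. The set $U\cap\partial Q(x,t)$ separates $V$ from $V'$ in $U$. Since $U$ is a topological plane or sphere, one of its components $\alpha$ already separates them \cite[Chapter V]{New51}. By \eqref{eq length}, $f_n(\alpha)$ lies in a closed disk $B$ of spherical radius $2C_0\eps$.

For large $n$ the set $f_n(U)$ is a round disk or the sphere, so $f_n(U)\setminus B$ is connected. It misses $f_n(\alpha)$. It meets $f_n(V')$, which joins two of $0,1,\infty$ and so cannot fit in $B$. Therefore it misses $f_n(V)$. We conclude that $f_n(\overline V)\subset B$, which proves equicontinuity.

Pass to a subsequence along which the $f_n$ converge uniformly on $Y$, and the disks $f_n(K_i)$ converge for each $i$. By our choice of extension, the $f_n$ then converge uniformly on each hole. By equicontinuity, $\sup_n\diam_\sigma f_n(\partial K_i)\to0$ as $i\to\infty$. The same holds for $f_n(K_i)$, since its interior omits $0,1,\infty$. So the $f_n$ converge uniformly on $\Ch$ to a map $G$.

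Put $d_i=\diam_\sigma G(K_i)=\lim_nd_i^n$. These numbers are square-summable by \eqref{eq energy}. For a line $\ell$, put
\[
\Delta_n(\ell)=\int_\ell\rho_n\,ds+\sum_{i\ge1:\ K_i\cap\ell\ne\emptyset}|d_i^n-d_i| .
\]
The integral of $\Delta_n$ over all horizontal lines, or over all vertical lines, is at most
\[
\int_\C\rho_n+\sum_{i\ge1}|d_i^n-d_i|\diam K_i .
\]
This tends to zero, because $|d_i^n-d_i|$ is bounded in $\ell^2$ and tends to zero for each $i$, while $\diam K_i$ is square-summable. Along a further subsequence, $\Delta_n(\ell)\to0$ for almost every such line. On these lines \eqref{eq length} passes to the limit and gives \eqref{eq tame} with $C=1$.
\end{proof}

\section{CLE carpets are uncrowded}\label{sec cle}

In this section we prove Proposition \ref{prop cle}. We write $B(z,r)$ for an open Euclidean disk. The letters $C,c$ denote positive constants depending at most on $\kappa$, which may change from line to line.

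The \emph{Brownian loop measure} $\mu$ of \cite{LW04} is obtained by forgetting the root in
\[
\int_\C\int_0^\infty\frac{1}{2\pi t^2}\,\Prob_{z,t}\,dt\,dz ,
\]
where $\Prob_{z,t}$ is the law of the Brownian bridge of duration $t$ from $z$ to $z$. The rooted measure is invariant under cyclic shifts of time. The measure $\mu$ is invariant under similarities, and gives finite mass to the loops in a bounded set whose diameter exceeds a given positive number.

Take a Poisson process of loops with intensity $\theta\mu$. The \emph{soup} in an open set $U$ consists of those loops contained in $U$. A \emph{chain} is a finite sequence of loops of a soup, each meeting the next. A \emph{cluster} is a maximal collection of its loops connected by chains. The \emph{hull} of a bounded set is the complement of the unbounded component of the complement of its closure.

\begin{theorem}[Sheffield--Werner \cite{SW12}]\label{thm sw}
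For each $\kappa\in(8/3,4]$ there is $\theta>0$ so that almost surely the following holds. The maximal hulls of clusters of the soup in $\D$ are pairwise disjoint closed Jordan domains $K_1,K_2,\ldots\subset\D$, with diameters tending to zero. They contain all loops of this soup and almost every point of $\D$. Their boundaries form a $\mathrm{CLE}_\kappa$.
\end{theorem}

Fix this $\theta$, and let $Y$ be the resulting carpet. We will bound $W(x,r)$ by the number of loops which cross between scales, plus a quantity which depends on a single annulus. Our first lemma handles the crossing loops. Estimates of this kind are standard; compare \cite{NW11}.

\begin{lemma}\label{lem cross}
There is $\beta>0$ so that the following holds for $0<r\le R/2$. The loops which meet both $\{|w|\le r\}$ and $\{|w|\ge R\}$, and whose hulls do not contain $B(0,r)$, have $\mu$-mass at most $C(r/R)^\beta$.
\end{lemma}

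\begin{proof}
By scaling, and summing over dyadic values of the maximum of $|w|$ on the loop, it is enough to treat $R=1$ and loops contained in $B(0,2)$. Such a loop, of duration $t$, visits both sets during a cyclic time interval of length at most $t/2$. At least a quarter of all cyclic shifts move this interval into $[0,3t/4]$. On $[0,3t/4]$ the bridge has density at most $4$ with respect to Brownian motion. So the mass is at most $C\int_0^\infty t^{-2}q(t)\,dt$. Here $q(t)$ is the supremum, over starting points, of the probability that Brownian motion visits both sets by time $3t/4$ without separating $B(0,r)$ from $\infty$.

Such a path has diameter at least $1/2$, so $q(t)\le Ce^{-c/t}$. After first visiting one of the sets, it must also cross each dyadic annulus between them. Started on the middle circle of such an annulus, it has a fixed positive probability of closing a circuit around $0$ before leaving. The strong Markov property gives $q(t)\le Cr^{2\beta}$ for some $\beta>0$. The geometric mean of the two bounds proves the lemma.
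\end{proof}

Call a cluster of the soup in $U$ \emph{exposed} if it does not lie in the interior of the hull of any loop of that soup. Let $\Sigma(U)$ be the sum of the squared diameters of the exposed clusters.

\begin{observation}\label{obs exposed}
Let $U\subset\D$. If a hole contains a cluster of the soup in $U$, then it contains an exposed one of at least the same diameter.
\end{observation}

Indeed, if the cluster lies in the interior of the hull of a loop, replace it by the cluster of that loop. The new cluster lies in the same hole and is at least as large. If we repeat this, the diameters of the loops used increase strictly, so the process stops.

\begin{lemma}\label{lem local}
Let $U\subset B(0,8)$ be an open set whose boundary lies in a union of three circles. Then $\E\,\Sigma(U)\le C$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm sw} to the soup in $B(0,2)$. The union of the maximal hulls meeting $B(0,1)$ has compact closure in $B(0,2)$. So there is $b\in(1,2)$ for which, with probability at least $1/2$, no chain of this soup joins $B(0,1)$ to $\{|w|\ge b\}$. The BK inequality for Poisson processes \cite{vdB96} says that increasing events occur disjointly with probability at most the product of their probabilities. Apply it to the loops of diameter greater than $\eps$ and let $\eps\to0$, as is done in \cite{SW12}. It shows that $k$ such chains, no two sharing a loop, exist with probability at most $2^{-k}$.

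Now fix $z$ and $s$, and consider the clusters of the soup in $U$ which meet $B(z,s)$ and have diameter in $[4s,8s)$. They lie in $B(z,9s)$. Each contains either a loop of diameter at least $(2-b)s$, or a chain in $B(z,2s)$ joining $B(z,s)$ to $\{|w-z|\ge bs\}$. Their number is therefore bounded by a random variable of mean at most $C$ which depends only on the loops in $B(z,9s)$.

None of these clusters is exposed if some loop in $U\setminus B(z,9s)$ winds around $z$. This event is independent of the loops in $B(z,9s)$. Let $d=\dist(z,\C\setminus U)$. The dyadic annuli about $z$ between radii $9s$ and $d$ contain such loops independently, each with a fixed positive probability. So the expected number of these clusters which are exposed is at most $C\min(1,(s/d)^{c})$.

Sum over the points $z\in s\mathbb Z^2$ for which $B(z,s)$ meets $U$, where $s\le4$. There are $O(s^{-2})$ of them, and only $O(s^{-3/2})$ have $d\le\sqrt s$. The clusters with diameter in $[4s,8s)$ thus contribute at most $C(s^{1/2}+s^{c/2})$ to $\E\,\Sigma(U)$. Now sum over dyadic $s\le4$.
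\end{proof}

\begin{proof}[Proof of Proposition \ref{prop cle}]
The carpet has zero area by Theorem \ref{thm sw}. Lemma \ref{lem local} and Observation \ref{obs exposed}, with $U=\D$, recover the square-summability of the diameters. It remains to prove \eqref{eq star} at all points simultaneously.

Put $r_k=64^{-k}$. Fix $N$ and $z\in\C$, and let $B=B(z,r_N/8)$. For $1\le k\le N$ put
\[
T_k=\{r_k/4\le|w-z|\le4r_k\},\qquad U_k=\{r_k/8<|w-z|<8r_k\}.
\]
The $U_k$ are disjoint. So the variables $v_k=r_k^{-2}\,\Sigma(U_k\cap\D)$ are independent, and $\E v_k\le C$ by Lemma \ref{lem local} and scaling. Say that a loop is \emph{counted at scale $k$} if it meets $T_k$, is not contained in $U_k$, and has a hull which does not contain $B$. Let $m_k$ be the number of loops in $\D$ counted at scale $k$.

\begin{claim}\label{claim W}
If $x\in Y\cap B$, then $W(x,r_k)\le1+m_k+4v_k$ for $1\le k\le N$.
\end{claim}

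The annulus $A=A(x,r_k)$ lies in $\{7r_k/8\le|w-z|\le3r_k\}$, at distance at least $5r_k/8$ from the complement of $T_k$. The hole $K_0$ contributes at most $1$ to $W(x,r_k)$. Any other hole $K$ which meets $A$ is the hull of a cluster $\mathcal C$ of the soup in $\D$. For at most $m_k$ of these holes does $\mathcal C$ contain a loop counted at scale $k$. Suppose that it does not. No loop in $\D$ has a hull containing $B$, since $x\in Y$. Hence every loop of $\mathcal C$ which meets $T_k$ lies in $U_k$.

If all loops of $\mathcal C$ lie in $U_k$, then $\mathcal C$ is a cluster of the soup in $U_k\cap\D$, of diameter $\diam K$. Otherwise, note that $\partial K$ meets $A$, since $A\subset\inte K$ would force $x\in\inte K$. So some loop of $\mathcal C$ passes within $r_k/8$ of $A$. Follow a chain from it to a loop not contained in $U_k$, stopping just before the first such loop. That loop misses $T_k$, so the stopped chain leaves $T_k$, and has diameter at least $r_k/2$.

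In both cases, Observation \ref{obs exposed} gives an exposed cluster of the soup in $U_k\cap\D$ which lies in $K$ and has diameter at least $\frac12\min(r_k,\diam K)$. Different holes give different clusters. This proves the claim.

\medskip
For a loop $\gamma$, let $n(\gamma)$ be the number of scales $k\le N$ at which it is counted. Then
\[
\mu\{\gamma:n(\gamma)\ge n\}\le CN\,64^{-\beta n}\qquad(n\ge1).
\]
To see this, let $k$ be the first scale at which $\gamma$ is counted, and apply Lemma \ref{lem cross} with center $z$. For $n=1$, use the pairs of radii $(4r_k,8r_k)$ and $(r_k/8,r_k/4)$. For $n\ge2$, use $(4r_{k+n-1},r_k/4)$. In each case the smaller disk contains $B$, so it is not contained in the hull of $\gamma$.

Fix $a>0$ with $e^a<64^\beta$. The exponential formula for Poisson processes gives
\[
\E\exp\Big(a\sum_{k\le N}m_k\Big)\le\exp\Big(\theta\int(e^{an(\gamma)}-1)\,d\mu(\gamma)\Big)\le e^{CN}.
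\]
So, for large $M$, the probability that $m_k>M$ for at least $N/3$ values of $k$ is at most $e^{CN-aMN/3}$. By independence, the probability that $v_k>M$ for at least $N/3$ values of $k$ is at most $2^N(C/M)^{N/3}$. Choose $M$, independently of $N$ and $z$, so that both bounds are at most $64^{-3N}$.

Cover $\overline\D$ by $O(64^{2N})$ disks $B$ of radius $r_N/8$. By the Borel--Cantelli lemma, almost surely, for all large $N$ neither event occurs for any of these disks. Claim \ref{claim W} then shows that every $x\in Y$ satisfies $W(x,r_k)\le1+5M$ for at least $N/3$ values of $k\le N$. This proves \eqref{eq star}.
\end{proof}

\section{Generalizations, open problems, and conjectures}\label{sec open}

Theorem \ref{main rigid} applies to every carpet of zero area with uniformly fat holes, meaning that $\area(K_i\cap B(z,r))\ge c\min(r,\diam K_i)^2$ for a fixed $c>0$ and all $z\in K_i\cap\C$. In that case a comparison of areas bounds $W(x,r)$ at all points and scales. Uniform quasidisks are uniformly fat \cite{Sch95}, so this includes Bonk's carpets of zero area. The inverse of Bonk's quasiconformal map is packing-conformal: it is absolutely continuous on almost every curve, and almost every curve meets the round carpet in zero length. By uniqueness, every packing-conformal map onto such a carpet is quasisymmetric on the carpet. This answers \cite[Question 1.8]{Nta23} for carpets of zero area.

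Next, condition \eqref{eq star} cannot be dropped at a single point. Let $D_0=\{|w|\ge2\}$, and fill the annulus $\{1<|w|<2\}$, up to a set of zero area, with disjoint closed disks $D_i$. Put $H(w)=(|w|-1)w/|w|$ for $|w|\ge1$, and $H(w)=0$ for $|w|\le1$. This map is Lipschitz. So the sets $K_i=H(D_i)$ are the holes of a carpet of zero area with square-summable diameters, and $H$ is packing-conformal. Condition \eqref{eq star} holds at every $x\ne0$, because $H$ is bi-Lipschitz near $H^{-1}(x)$. But $H$ collapses a whole disk.

One may still hope to weaken \eqref{eq star}. We used it twice, first to rule out collapsing and then in Lemma \ref{lem density}. We do not know whether, for carpets as in Theorem \ref{thm nta}, two packing-conformal homeomorphisms must always have equivalent round carpets as their domains.

Finally, Theorem \ref{main unif} produces a random round carpet $S_\kappa$, about which we have proved only that its area is zero. It would be interesting to know whether $S_\kappa$ determines $\kappa$, and whether it is a limit of circle packings built from lattice models. We expect at least the following.

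\begin{conjecture}
The Hausdorff dimension of $S_\kappa$ is almost surely a constant, and this constant is less than $2$.
\end{conjecture}

\end{document}
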